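\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title{Automorphism groups of Dini continuous geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphisms of a smooth $G$-structure of finite type form a Lie group.
We prove the same, with the same bound on the dimension, for structures which are only
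Dini continuous and therefore cannot be prolonged.
This covers H\"older metrics and conformal structures of any signature.
For every $G$ of positive dimension, the Dini condition is also necessary.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
This article is concerned with geometric structures of low regularity and their symmetries.
Lorentzian metrics which are merely continuous or H\"older continuous occur in general relativity \cite{CG}.
Another source is hyperbolic dynamics, where the stable and unstable bundles of a symplectic Anosov
system define an invariant metric of split signature which is usually no better than H\"older (cf.~\cite{Kanai}).

By the theorem of Myers and Steenrod \cite{MS}, the isometries of a smooth Riemannian manifold form a Lie group.
The same holds for the automorphisms of any smooth $G$-structure of finite type \cite[Chapter I]{Kobayashi}.
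The proof prolongs the structure until it becomes a parallelization, and each prolongation costs one derivative.
We address the question of how much regularity the conclusion itself requires.

In definite signature much is known. The regularity of isometries of H\"older Riemannian metrics
was studied by Calabi and Hartman \cite{CH} and by Taylor \cite{Taylor}, and that of conformal maps in \cite{JLS}.
Matveev and Troyanov \cite{MT} treated Finsler metrics of low regularity and their isometry groups.
In these settings, compactness comes from an invariant distance or from quasiconformality.
Neither is available for a general $G$, and for a H\"older metric there is not even a geodesic equation.
Results on the Hilbert--Smith conjecture, such as \cite{RS} or the recently announced \cite{OpenAI},
assume that the group is locally compact, which is the point at issue.
The extensions of the Myers--Steenrod theorem in \cite{FM, Cartan} concern the topology of the group
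for smooth Cartan geometries.
As far as we know, the question was open already for H\"older metrics of indefinite signature.

Our main result (Theorem \ref{thm: main}) says that the $C^1$ automorphisms of a Dini continuous structure of
finite type on a connected manifold form a Lie group, whose dimension obeys the classical bound.
Moreover, an automorphism is determined by a finite order of contact at one point.
The algebraic type of the structure may vary from point to point.
The hypothesis is optimal: for every $G$ of positive dimension and every modulus of continuity which is not Dini,
we construct a $G$-structure with this modulus whose automorphisms do not form a Lie transformation group
(Theorem \ref{thm: sharp}).

Instead of the structure, we prolong only its symbol.
The full prolongation of the symbol is the kernel of a Korn inequality \cite{Smith}.
Together with Campanato's iteration \cite{Campanato}, this shows that an automorphism near the identity
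is approximated by an element of the prolongation.
The error, however, is governed by the oscillation of the structure and is not small compared with the displacement.
So the approximation says nothing about automorphisms which are very near the identity.
We therefore apply it to the first iterate which leaves a fixed neighbourhood of the identity, and
return to the original map by an estimate of Bochner and Montgomery \cite{BM}.
The outcome is a doubling inequality, which replaces the uniqueness theorem for ordinary differential equations
in the classical proof.

Here is an outline of the article.
Section \ref{sec: recollections} fixes the terminology and states the facts on transformation groups that we use.
In Section \ref{sec: local} we compare local isomorphisms with the prolongation of the symbol.

Section \ref{sec: automorphisms} contains the doubling inequality, unique continuation and the main theorem.
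On a compact manifold, finite type can be weakened to ellipticity, as we explain in Section \ref{sec: elliptic}.

Section \ref{sec: examples} applies the results to metrics, conformal structures, symmetric tensors
and structures of higher order.
The counterexamples and the linear estimates are in the appendix.

\section{Recollections on geometric structures}
\label{sec: recollections}
Manifolds are smooth, Hausdorff and second countable, and so are Lie groups.
We give $V=\R^n$ the maximum norm and $\gl(V)$ the associated operator norm.

\subsection{Moduli of continuity}
A \emph{modulus} is a continuous, non-decreasing, concave function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0.$
In particular, $\omega(t)/t$ is non-increasing. We set
\[
\omega^*(t)=\sum_{i\geq 0}\omega(2^{-i}t).
\]
The modulus is \emph{Dini} if $\int_0^1\omega(t)\,dt/t<\infty$, or equivalently if $\omega^*(1)<\infty.$
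In that case $\omega^*(t)\to0$ as $t\to0.$ The moduli $t^\alpha$, $0<\alpha\leq1$, are Dini.

\subsection{Geometric structures and their symbols}
Let $M$ be a manifold of dimension $n$ with frame bundle $L(M)$, and let $Z$ be a manifold with a smooth action of $GL(V).$

\begin{Def}
A \emph{geometric structure} on $M$ is a continuous map $\sigma\colon L(M)\to Z$ with
$\sigma(eA)=A^{-1}\sigma(e)$ for all $A\in GL(V).$
A \emph{local isomorphism} from $(M,\sigma)$ to $(M',\sigma')$ is a $C^1$ map $f$ from an open subset of $M$ to $M'$
which has invertible differential and satisfies $\sigma'\circ df=\sigma.$
If both structures coincide, we speak of a \emph{local automorphism}.
\end{Def}

In a chart, we evaluate $\sigma$ on the coordinate frame and regard it as a map from an open subset of $V$ to $Z.$
The condition on $f$ then reads
\begin{equation}
\label{eq: iso}
\sigma'(f(x))=Df(x)\cdot\sigma(x).
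\end{equation}
The structure is \emph{of class $C^{0,\omega}$} if locally, in charts of $M$ and $Z$, one has
$|\sigma(x)-\sigma(y)|\leq C\omega(|x-y|).$
It is a \emph{Dini structure} if near each point this holds for some Dini modulus.

\begin{ex}
For a closed subgroup $G\leqslant GL(V)$ and $Z=GL(V)/G$ one obtains the continuous $G$-structures.
If $Z$ is a tensor representation, one obtains the continuous tensor fields.
\end{ex}

The \emph{symbol} of $\sigma$ at $x$ is the Lie algebra $\g\subseteq\gl(V)$ of the stabilizer of $\sigma(x).$
It is well defined up to conjugation. Its \emph{full prolongation} is
\[
\p(\g)=\{p\colon V\to V\ \text{polynomial}\mid Dp(y)\in\g\ \text{for all}\ y\}=V\oplus\g\oplus\g^{(1)}\oplus\cdots,
\]
where $\g^{(k)}$ is the part which is homogeneous of degree $k+1.$

\begin{Def}
The algebra $\g$ is of \emph{finite type} if $\g^{(d)}=0$ for some $d\geq1.$ The least such $d$ is its \emph{order}.
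It is \emph{elliptic} if it contains no matrix of rank one.
A structure is of finite type (resp.~elliptic) if its symbol at every point is.
\end{Def}

If $\g$ has order $d$, the elements of $\p(\g)$ have degree at most $d.$
In the examples we use that $\g$ is of finite type if and only if its complexification contains no matrix of rank one \cite{GQS}.

\subsection{Transformation groups}
We endow the group $\Diff^1(M)$ with the topology of locally uniform $C^1$ convergence of maps and their inverses.
It is a Polish group. The automorphisms of $\sigma$ form a closed subgroup $\Aut(\sigma).$
We need three standard facts.
\begin{itemize}
\item[(T1)] A sequence $(f_k)$ in a Polish group converges if both $f_l^{-1}f_k$ and $f_kf_l^{-1}$
tend to the identity as $k,l\to\infty$ \cite[1.2]{BK}.
\item[(T2)] A locally compact Hausdorff group is a Lie group if some neighbourhood of the identity contains no
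non-trivial subgroup (Gleason and Yamabe, see \cite{MZ}).
\item[(T3)] If a Lie group $H$ acts continuously on $M$ by $C^1$ maps, then $H\times M\to M$ is of class $C^1$
(Bochner and Montgomery, see \cite[Chapter V]{MZ}).
\end{itemize}

\section{Local isomorphisms of Dini structures}
\label{sec: local}

\subsection{The local setting}
A \emph{cube} is a set $Q=Q(x,r)=\{y\in V\mid |y-x|\leq r\}.$
We write $\lambda Q=Q(x,\lambda r)$ and $W_R=Q(0,R).$ For a $C^1$ map $u\colon Q\to V$ we set
\[
\|u\|_Q=\max\Big\{r^{-1}\sup_Q|u|,\ \sup_Q|Du|\Big\}.
\]
Comparing coefficients, one finds $c=c(n,d)\in(0,1]$ such that every polynomial map $p$ of degree at most $d$ satisfies
\begin{equation}
\label{eq: polynomial}
\sup_{\lambda Q}|p|\geq c\lambda^d r\|p\|_Q\qquad(0<\lambda\leq1).
\end{equation}

Throughout this section, $\sigma$ and $\sigma'$ are Dini structures, written in charts in which $\sigma(0)=\sigma'(0)=z_0.$
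We identify a neighbourhood of $z_0$ with a neighbourhood of $0$ in a normed vector space $E$, and
choose a Dini modulus $\omega$ such that, near $0$,
\[
|\sigma(x)-\sigma(y)|\leq\omega(|x-y|),\qquad|\sigma'(x)-\sigma'(y)|\leq\omega(|x-y|).
\]
Let $\ell\colon\gl(V)\to E$ be the infinitesimal action at $z_0.$ Its kernel is the symbol $\g$ at $0.$
For a local isomorphism $f$ whose domain contains $Q$, we always write $u=f-\id.$
We put $\|u\|_Q=\infty$ if $f(Q)$ leaves the chart.

\begin{Lemma}
\label{lem: linearization}
For each $\epsilon\in(0,1]$ there are $\delta_0\in(0,1]$ and $R_0>0$ with the following property.
Let $R\leq R_0$ and let $f$ be a local isomorphism with $Q\cup f(Q)\subseteq W_R$ and $|Du|\leq\delta_0$ on $Q.$
Then for all $x,y\in Q$
\begin{align}
|\ell(Du(x)-Du(y))|&\leq\epsilon|Du(x)-Du(y)|+4\omega(|x-y|),\label{eq: two point}\\
|\ell(Du(x))|&\leq\epsilon|Du(x)|+3\omega(R).\label{eq: one point}
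\end{align}
\end{Lemma}
\begin{proof}
The smooth map $F(A,z)=(I+A)\cdot z$ has differential $(A,z)\mapsto\ell(A)+z$ at the origin.
Hence, for small arguments,
\[
|\ell(A-A')|\leq\epsilon|A-A'|+2|z-z'|+|F(A,z)-F(A',z')|.
\]
By (\ref{eq: iso}), $F(Du(x),\sigma(x))=\sigma'(f(x)).$
As $f$ is $2$-Lipschitz on $Q$ and $\omega(2t)\leq2\omega(t)$, we obtain (\ref{eq: two point}).
The choice $(A',z')=(0,0)$ gives (\ref{eq: one point}).
\end{proof}

\subsection{Approximation by the prolongation}
From now on in this section, $\g$ is of finite type and has order $d.$
It will matter that the next estimate holds on the whole cube, up to its boundary.

\begin{Prop}
\label{prop: linear}
There are $\epsilon_0\in(0,1]$ and $C$, depending only on $\ell$, with the following property.
Let $Q$ be a cube of side $s$, let $\mu$ be a Dini modulus and let $0\leq\epsilon\leq\epsilon_0.$
Consider the maps $u\in C^1(Q,V)$ such that
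\begin{equation}
\label{eq: linear}
|\ell(Du(x)-Du(y))|\leq\epsilon|Du(x)-Du(y)|+\mu(|x-y|)\qquad(x,y\in Q).
\end{equation}
\begin{itemize}
\item[(a)] The derivatives of those $u$ which satisfy $|Du|\leq1$ are equicontinuous on $Q.$
\item[(b)] For each $u$ there is $p\in\p(\g)$ with
\[
\sup_Q|Du-Dp|\leq C\Big(\sup_Q|\ell(Du)|+\epsilon\sup_Q|Du|+\mu^*(s)\Big).
\]
\end{itemize}
\end{Prop}
\begin{proof}
See Section \ref{subsec: linear estimates}.
\end{proof}

\begin{Def}
Let $0<\kappa\leq1/4.$ A pair $(\delta,R)$ with $0<\delta\leq\kappa$ and $W_R$ inside both charts is \emph{$\kappa$-adapted}
if the following holds for every cube $Q\subseteq W_R.$
The local isomorphisms $f$ with $f(Q)\subseteq W_R$ and $\sup_Q|Du|\leq3\delta$ have equicontinuous derivatives on $Q$,
and for each of them there is $p\in\p(\g)$ with
\[
\|u-p\|_Q\leq\kappa\delta.
\]
\end{Def}

A pair stays adapted when $R$ is decreased.

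\begin{Prop}
\label{prop: adapted}
For every $\kappa\in(0,1/4]$ there is a $\kappa$-adapted pair.
\end{Prop}
\begin{proof}
Choose $\epsilon\in(0,\epsilon_0]$ with $12C\epsilon\leq\kappa$, then $\delta_0$ and $R_0$ as in Lemma \ref{lem: linearization},
and then $\delta\leq\min\{\kappa,\delta_0/3\}.$
For $R\leq R_0$, Proposition \ref{prop: linear} applies with $\mu=4\omega.$
It gives the equicontinuity and, in view of (\ref{eq: one point}), an element $p$ with
\[
\sup_Q|Du-Dp|\leq6C\epsilon\delta+C\big(3\omega(R)+4\omega^*(2R)\big).
\]
For small $R$ this is at most $\kappa\delta.$
It remains to add a constant to $p$ so that $u-p$ vanishes at the centre of $Q.$
\end{proof}

\begin{Cor}
\label{cor: lower bound}
Let $0<\lambda\leq1$ and $\kappa=c\lambda^d/4$, and let $(\delta,R)$ be $\kappa$-adapted.
Let $Q$ be a cube of radius $r$ with $2Q\subseteq W_R.$
If a local isomorphism satisfies $\delta\leq\|u\|_Q\leq3\delta$, then
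\[
\sup_{\lambda Q}|u|\geq2\kappa\delta r.
\]
\end{Cor}
\begin{proof}
We have $f(Q)\subseteq2Q$, so there is $p\in\p(\g)$ with $\|u-p\|_Q\leq\kappa\delta.$
Then $\|p\|_Q\geq3\delta/4$, and (\ref{eq: polynomial}) gives $\sup_{\lambda Q}|p|\geq3\kappa\delta r.$
\end{proof}

\section{Automorphisms of Dini structures}
\label{sec: automorphisms}
In this section, $\sigma$ is a Dini structure of finite type on $M.$
Unless stated otherwise, we use Section \ref{sec: local} with $\sigma'=\sigma$ and the same chart on both sides.

\subsection{Iteration and doubling}
The first lemma is the estimate underlying \cite{BM}. It does not involve $\sigma.$
We write $u_j=f^j-\id.$

\begin{Lemma}
\label{lem: iteration}
Let $f$ be a $C^1$ map whose iterates $f^j$, $j\leq m$, are defined on $Q$ with values in the chart.
Suppose that $|Du_j|\leq1/4$ on $Q$ for $j<m.$ If $y$ and $f(y)$ lie in $Q$, then
\[
\tfrac34\,m|u(y)|\leq|u_m(y)|\leq\tfrac54\,m|u(y)|.
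\]
\end{Lemma}
\begin{proof}
We have $f^{j+1}(y)-f^j(y)=u(y)+u_j(f(y))-u_j(y)$ and $|u_j(f(y))-u_j(y)|\leq|u(y)|/4.$
Now sum over $0\leq j<m.$
\end{proof}

For the next two lemmas, we fix a chart centred at a point where the symbol has order $d.$
We also fix $0<\lambda\leq1/2$, $\kappa=c\lambda^d/4$, a $\kappa$-adapted pair $(\delta,R)$,
and a cube $Q$ of radius $r$ with $2Q\subseteq W_R.$

\begin{Lemma}
\label{lem: extension}
If a local automorphism defined on $Q$ satisfies $\|u\|_{\lambda Q}\leq\kappa\delta$, then $\|u\|_Q\leq\delta.$
\end{Lemma}
\begin{proof}
Postponed until Section \ref{subsec: proofs}.
\end{proof}

The bound $\delta$ in this lemma does not improve when $\|u\|_{\lambda Q}$ tends to zero.
The following doubling inequality makes up for this.

\begin{Lemma}
\label{lem: doubling}
If a local automorphism defined on $2Q$ satisfies $\|u\|_{2Q}\leq\delta$, then
\[
\sup_{\lambda Q}|u|\geq\frac{c\lambda^d}{10}\,\sup_{\frac12Q}|u|.
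\]
\end{Lemma}
\begin{proof}
Postponed until Section \ref{subsec: proofs}.
\end{proof}

\subsection{Unique continuation}

\begin{Prop}
\label{prop: propagation}
Let $U\subseteq M$ be open and connected, and let $f_k\colon U\to M$ be local automorphisms.
If $f_k\to\id$ in $C^1$ on some non-empty open set, then $f_k\to\id$ in $C^1$ locally uniformly on $U.$
\end{Prop}
\begin{proof}
Let $S\subseteq U$ be the set of points near which $f_k\to\id$ uniformly in $C^1.$ It is open and non-empty.
Take a chart centred at a point of $\overline S\cap U.$
Let $\lambda=1/8$ and choose $\kappa$ and $(\delta,R)$ as above, with $W_R\subseteq U.$
We claim that for every cube with $4Q\subseteq W_R$
\begin{equation}
\label{eq: step}
\|f_k-\id\|_{\frac14Q}\to0\quad\Longrightarrow\quad\|f_k-\id\|_{\frac12Q}\to0.
\end{equation}
Indeed, Lemma \ref{lem: extension} applied to $2Q$ gives $\|f_k-\id\|_{2Q}\leq\delta$ for large $k.$
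By Lemma \ref{lem: doubling}, $f_k\to\id$ uniformly on $\frac12Q.$
The derivatives are equicontinuous there, so they converge as well.

Now pick $x\in S$ with $|x|<R/16.$
Apply (\ref{eq: step}) to the cubes $Q(x,2^{-i}R/8)$, starting with a large $i$ and descending to $i=0.$
We obtain $C^1$ convergence on $Q(x,R/16)$, which is a neighbourhood of $0.$
So $S$ is closed in $U$, and $S=U.$
\end{proof}

\begin{Cor}
\label{cor: contact}
Let $f\colon U\to M$ be a local automorphism with $U$ connected, and let $d$ be the order of the symbol at $x\in U.$
If $|f(y)-y|=O(|y-x|^s)$ in a chart, for some real number $s>d$, then $f=\id.$
\end{Cor}
\begin{proof}
Centre the chart at $x$ and put $h(\rho)=\sup_{W_\rho}|u|.$
Since $s>1$, we have $u(0)=0$ and $Du(0)=0$, so that $\|u\|_{W_\rho}\to0$ as $\rho\to0.$
Choose $\lambda<1/2$ so small that $b:=c\lambda^d/10>(2\lambda)^s.$
Lemma \ref{lem: doubling} gives $h(2\lambda\rho)\geq b\,h(\rho)$ for all small $\rho.$ Hence, for all $k$,
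\[
b^kh(\rho)\leq h\big((2\lambda)^k\rho\big)=O\big((2\lambda)^{ks}\big),
\]
which forces $h(\rho)=0.$
Now apply Proposition \ref{prop: propagation} to the constant sequence $f_k=f.$
\end{proof}

\begin{Cor}
\label{cor: convergence}
Let $M$ be connected. Suppose that a sequence in $\Aut(\sigma)$ converges in $C^1$ on a non-empty open set
to a map $h$ with invertible differential. Then it converges in $\Aut(\sigma).$
\end{Cor}
\begin{proof}
Let $(f_k)$ be the sequence and $y$ a point of the open set.
By the inverse function theorem, the maps $f_k^{-1}$ converge in $C^1$ near $h(y)$ to a local inverse of $h.$
Thus, as $k,l\to\infty$, we have $f_l^{-1}f_k\to\id$ in $C^1$ near $y$ and $f_kf_l^{-1}\to\id$ in $C^1$ near $h(y).$
By Proposition \ref{prop: propagation}, both statements hold locally uniformly on $M.$
The inverses of these maps are of the same form, so (T1) applies.
\end{proof}

\subsection{The automorphisms of a Dini structure of finite type}
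We are now in a position to prove our main result.

\begin{Thm}
\label{thm: main}
Let $\sigma$ be a Dini structure of finite type on a connected manifold $M$,
and let $\g$ be its symbol at an arbitrary point $x.$
\begin{itemize}
\item[(a)] With the $C^1$ topology, $\Aut(\sigma)$ is a Lie group, and its action on $M$ is of class $C^1.$
\item[(b)] We have $\dim\Aut(\sigma)\leq n+\dim\g+\dim\g^{(1)}+\dim\g^{(2)}+\cdots.$
\item[(c)] If $\g^{(1)}=0$ and $e$ is a frame at $x$, then $f\mapsto df(e)$ is a homeomorphism of $\Aut(\sigma)$
onto a closed subset of $L(M).$
\end{itemize}
\end{Thm}
\begin{proof}
We work in a chart centred at $x.$
Given $\kappa\in(0,1/4]$, choose a $\kappa$-adapted pair $(\delta,R)$ and set $r=R/2$, $Q=W_r$ and
\[
\mathcal U=\{f\in\Aut(\sigma)\mid\|f-\id\|_Q\leq\delta\}.
\]
This is a closed neighbourhood of the identity.

(a) By the Arzel\`a--Ascoli theorem, every sequence in $\mathcal U$ has a subsequence which converges in $C^1(Q).$
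The limit has invertible differential, so the subsequence converges in $\Aut(\sigma)$ by Corollary \ref{cor: convergence}.
Hence $\mathcal U$ is compact.

Suppose that all powers of $f$ lie in $\mathcal U.$
Then Lemma \ref{lem: iteration} gives $\frac34m|u(y)|\leq\delta r$ for all $m$ and all $y\in\frac12Q.$
So $u=0$ on $\frac12Q$, and $f=\id$ by Corollary \ref{cor: contact}.
Thus $\mathcal U$ contains no non-trivial subgroup, and the claim follows from (T2) and (T3).

(b) Choose a bounded linear projection $\Pi$ of $C^0(W_1,V)$ onto the finite-dimensional space $\p(\g).$
By dilation we obtain a projection of the same norm on $C^0(Q,V)$, again denoted by $\Pi.$
We take $\kappa$ so small that $3\kappa\|\Pi\|<c(1-\kappa).$

By (a), each element $\xi$ of the Lie algebra of $\Aut(\sigma)$ defines a continuous vector field $X_\xi$,
which depends linearly on $\xi.$
It suffices to show that $\Pi X_\xi\neq0$ for $\xi\neq0.$
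The one-parameter group $\varphi_t=\exp(t\xi)$ is not contained in $\mathcal U.$
After replacing $\xi$ by $-\xi$ if necessary, there is therefore a least $t>0$ such that $u=\varphi_t-\id$
satisfies $\|u\|_Q=\delta.$ From
\[
u(y)=\int_0^tD\varphi_s(y)X_\xi(y)\,ds
\]
we get $|u-tX_\xi|\leq\delta|tX_\xi|$ on $Q.$
It follows that $|tX_\xi|\leq2\delta r$ and then that $|u-tX_\xi|\leq2\kappa\delta r.$
Choose $p\in\p(\g)$ with $\|u-p\|_Q\leq\kappa\delta.$
Then $\sup_Q|p-tX_\xi|\leq3\kappa\delta r.$ If $\Pi X_\xi$ were zero, (\ref{eq: polynomial}) would give
\[
c(1-\kappa)\delta r\leq\sup_Q|p|=\sup_Q|\Pi(p-tX_\xi)|\leq3\kappa\|\Pi\|\delta r,
\]
contrary to the choice of $\kappa.$

(c) The map is continuous, so we have to show that it is proper and injective.
Suppose that $df_k(e)$ converges to a frame $e'.$ Then $\sigma(e')=\sigma(e).$
We choose charts in which $e$ and $e'$ are the coordinate frames at $0$,
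and write $\sigma$ and $\sigma'$ for the structure in these two charts.
Let $(\delta,R)$ be $\frac14$-adapted for them. We claim that every automorphism satisfies
\begin{equation}
\label{eq: one jet}
|f(0)|\leq R/4,\quad|Du(0)|\leq\delta/4\quad\Longrightarrow\quad f(W_{R/2})\subseteq W_R,\quad\sup_{W_{R/2}}|Du|\leq\delta.
\end{equation}
Consider the set of $t\in(0,R/2]$ such that $f(W_t)\subseteq W_R$ and $|Du|\leq\delta$ on $W_t.$
It is non-empty and closed.
The elements of $\p(\g)$ are affine, so for $t$ in this set we have $|Du-Du(0)|\leq\delta/2$ on $W_t.$
Hence $|Du|\leq3\delta/4$ and $|f|\leq7R/8$ on $W_t.$ So the set is also open, which proves (\ref{eq: one jet}).

Applying (\ref{eq: one jet}) to $f_k$ for large $k$, we find a subsequence which converges in $C^1(W_{R/2})$,
and therefore in $\Aut(\sigma)$ by Corollary \ref{cor: convergence}. This proves properness.
For $e'=e$, (\ref{eq: one jet}) shows that the stabilizer of $e$ is contained in $\mathcal U.$ Hence it is trivial.
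\end{proof}

\begin{Rmk}
The Dini condition entered only through Proposition \ref{prop: adapted}.
If $\g=0$, then $\ell$ is injective, and that proposition follows directly from Lemma \ref{lem: linearization} for any modulus.
So for discrete $G$, the theorem holds for all continuous $G$-structures.
For every other $G$ of finite type, the Dini condition is necessary by Theorem \ref{thm: sharp}.
\end{Rmk}

\subsection{Proofs of Lemmas \ref{lem: extension} and \ref{lem: doubling}}
\label{subsec: proofs}

\begin{proof}[Proof of Lemma \ref{lem: extension}]
Suppose that $\|u\|_Q>\delta.$
As long as $\|u\|_{tQ}\leq\delta$, the set $f(tQ)$ stays in $W_R$ and $\|u\|_{tQ}$ depends continuously on $t.$
Hence $\|u\|_{tQ}=\delta$ for some $t\in(\lambda,1).$
Corollary \ref{cor: lower bound}, applied to $tQ$, gives
\[
\sup_{\lambda Q}|u|\geq\sup_{\lambda tQ}|u|\geq2\kappa\delta\,tr>\kappa\delta\,\lambda r.
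\]
This contradicts $\|u\|_{\lambda Q}\leq\kappa\delta.$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: doubling}]
On $2Q$ we have $|u|\leq2\delta r$ and $|Du|\leq\delta.$ In particular, $f(\frac12Q)\subseteq Q.$
Suppose that $f^j$ is defined on $Q$ and that $\|u_j\|_Q\leq\delta$, as is the case for $j=0.$
Then $f^j(Q)\subseteq2Q$, so $f^{j+1}=f\circ f^j$ is a local automorphism defined on $Q$, and
\[
\|u_{j+1}\|_Q\leq\max\{3\delta,\ 2\delta+\delta^2\}=3\delta.
\]

If $\|u_j\|_Q\leq\delta$ for all $j$, then $u=0$ on $\frac12Q$ by Lemma \ref{lem: iteration}, and there is nothing to prove.
Otherwise, let $m$ be the first index with $\|u_m\|_Q>\delta.$ Then $\|u_m\|_Q\leq3\delta$,
and Corollary \ref{cor: lower bound}, applied to $f^m$, yields
\[
\sup_{\lambda Q}|u_m|\geq2\kappa\delta r\geq\frac{2\kappa}{3}\sup_{\frac12Q}|u_m|.
\]
By Lemma \ref{lem: iteration}, which applies at every point of $\frac12Q$, it follows that
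\[
\frac54\,m\sup_{\lambda Q}|u|\geq\frac{2\kappa}{3}\cdot\frac34\,m\sup_{\frac12Q}|u|.
\]
Since $2\kappa/5=c\lambda^d/10$, this is the assertion.
\end{proof}

\section{Elliptic structures on compact manifolds}
\label{sec: elliptic}
On a compact manifold no unique continuation is needed, and interior estimates suffice.
We obtain the following extension of a theorem of Ochiai \cite{Ochiai}.

\begin{Thm}
\label{thm: elliptic}
Let $\sigma$ be an elliptic Dini structure on a compact manifold $M$ without boundary.
Then $\Aut(\sigma)$ is a Lie group in the $C^1$ topology.
\end{Thm}
\begin{proof}
Combine Lemma \ref{lem: linearization} with Proposition \ref{prop: interior} of the appendix.
Around each point we get a cube $Q$ and a number $\delta\in(0,1/4]$ such that the automorphisms with $\|u\|_Q\leq\delta$
have equicontinuous derivatives on $\frac12Q.$
Finitely many of the cubes $\frac12Q$ cover $M.$
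Let $\mathcal U$ be the set of automorphisms which satisfy the corresponding bounds.
It is relatively compact in $C^1(M,M)$, and by Lemma \ref{lem: iteration} it contains no non-trivial subgroup.
As $\Diff^1(M)$ is open in $C^1(M,M)$, the set $\mathcal U$ contains a compact neighbourhood of the identity in $\Aut(\sigma).$
Now use (T2).
\end{proof}

\begin{ex}
The automorphisms of a Dini continuous almost complex structure on a compact manifold form a Lie group.
In the smooth case this is due to Boothby, Kobayashi and Wang \cite{BKW}.
\end{ex}

\section{Examples of Dini structures of finite type}
\label{sec: examples}
In this section, $M$ is connected.

\subsection{Metrics and conformal structures}
Recall that $\mathfrak o(p,q)^{(1)}=0.$ For $n=p+q\geq3$, one has $\mathfrak{co}(p,q)^{(1)}\cong V^*$
and $\mathfrak{co}(p,q)^{(2)}=0$ \cite[Chapter I]{Kobayashi}.
So Theorem \ref{thm: main} and Corollary \ref{cor: contact} specialize as follows.

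\begin{Thm}
Let $g$ be a Dini continuous metric of any signature on $M.$
\begin{itemize}
\item[(a)] The $C^1$ isometries form a Lie group of dimension at most $n(n+1)/2.$
This group acts freely, with closed orbits, on the frame bundle.
In particular, an isometry is determined by its $1$-jet at one point.
\item[(b)] If $n\geq3$, the $C^1$ conformal transformations form a Lie group of dimension at most $(n+1)(n+2)/2.$
If one of them satisfies $|f(y)-y|=O(|y-x|^s)$ for some $x$ and some $s>2$, then it is the identity.
\end{itemize}
\end{Thm}

\begin{ex}
Let $f$ be a smooth Anosov diffeomorphism preserving a symplectic form $\Omega.$
Its stable and unstable bundles are Lagrangian and H\"older continuous. Hence
\[
g(v,w)=\Omega(v^s,w^u)+\Omega(w^s,v^u)
\]
is a H\"older metric of split signature. Its isometry group is a Lie group by the theorem.
This group contains $f$, so it preserves no Riemannian distance.
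\end{ex}

\subsection{Symmetric tensor fields}
The next example shows the use of letting the symbol vary.

\begin{Prop}
Let $F$ be a Dini continuous symmetric covariant tensor field of degree at least two on $M.$
Suppose that $F(v,\cdot,\ldots,\cdot)\neq0$ for every non-zero tangent vector $v.$
Then the $C^1$ diffeomorphisms preserving $F$ form a Lie group.
\end{Prop}
\begin{proof}
At a given point, regard $F$ as a real polynomial on $V.$
A complex matrix $v\otimes\xi$ of rank one sends it to $-\xi\,\partial_vF.$
If this vanishes, then $F$ is annihilated by the real and the imaginary part of $v$, which is excluded.
So $F$ is of finite type, and Theorem \ref{thm: main} applies.
\end{proof}

\subsection{Structures of higher order}
Let $r\geq2$ and let $L^r(M)$ be the bundle of $r$-frames.
A \emph{structure of order $r$} is an equivariant map $\sigma$ from $L^r(M)$ to a manifold $Z$
on which the group of invertible $r$-jets at $0\in V$ acts smoothly.
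Let $N=S^rV^*\otimes V$ be the structure group of $L^r(M)\to L^{r-1}(M).$
We say that $\sigma$ is of \emph{finite type} if, for each of its values,
the complexified Lie algebra of the stabilizer in $N$ contains no non-zero element $\xi^r\otimes v.$

\begin{Prop}
The $C^r$ automorphisms of a Dini continuous structure of order $r$ and of finite type form a Lie group in the $C^r$ topology.
\end{Prop}
\begin{proof}
Let $M_1$ be one of the at most two components of $L^{r-1}(M).$
It suffices to treat the open subgroup of automorphisms which preserve it.
Let $V_1$ be the space of $(r-1)$-jets of vector fields at $0\in V.$
Over $M_1$, the bundle $L^r(M)$ is a reduction of $L(M_1)$ to $N\leqslant GL(V_1)$,
where $\psi\in N$ acts by $X\mapsto X+\partial_{X(0)}\psi.$
Hence $\sigma$ induces a Dini structure $\sigma_1\colon L(M_1)\to GL(V_1)\times_NZ.$
Its symbols are the Lie algebras of the stabilizers in $N.$
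Over the complex numbers, $X\mapsto\partial_{X(0)}\psi$ has rank one only if $\psi=\xi^r\otimes v$, so $\sigma_1$ is of finite type.
Lifting to $M_1$ embeds our Polish group topologically into the Lie group $\Aut(\sigma_1).$
A Polish subgroup is closed, and so it is a Lie group.
\end{proof}

\section{Appendix}

\subsection{Necessity of the Dini condition}
The examples below use slow twists, of the kind found in \cite{John} and \cite{CH}.
We arrange them periodically, as in the conjugation method of Anosov and Katok \cite{AK}.
By a \emph{Lie transformation group} we mean a group of homeomorphisms which admits some Lie group structure
making the action continuous.

\begin{Thm}
\label{thm: sharp}
Let $n\geq2$, let $G\leqslant GL(V)$ be a closed subgroup of positive dimension, and let $\omega$ be a modulus which is not Dini.
Then the torus $T^n=V/\Z^n$ carries a $G$-structure $\sigma$ of class $C^{0,\omega}$ such that $\Aut(\sigma)$
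is not a Lie transformation group.

If $G$ has an unbounded one-parameter subgroup, one can arrange that the same holds for the group of bi-Lipschitz
homeomorphisms which preserve $\sigma$ almost everywhere.
\end{Thm}
\begin{proof}
Fix a non-zero element $B$ of the Lie algebra of $G.$
If possible, we take it such that $\{e^{aB}\mid a>0\}$ is unbounded.

We first construct a single twist. Let $|\cdot|_2$ be the Euclidean norm, and let $\chi$ be a smooth non-increasing function
which equals $1$ on $[0,1]$ and $0$ on $[2,\infty).$
Let $a>0$ and an integer $i_0$ be given. Since $\sum_i\omega(2^{-i})=\infty$, there are finitely many numbers
$c_i\in[0,\omega(2^{-i})]$, $i\geq i_0$, with sum $a.$ Put
\[
\theta(z)=\sum_ic_i\chi(2^i|z|_2),\qquad\Psi(z)=e^{\theta(z)B}z.
\]
Then
\begin{equation}
\label{eq: twist}
D\Psi(z)=e^{\theta(z)B}\Big(I+\sum_ic_iS_0(2^iz)\Big),\qquad S_0(z)=\frac{\chi'(|z|_2)}{|z|_2}\,Bzz^{T}.
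\end{equation}
The smooth function $S_0$ vanishes outside $\{1<|z|_2<2\}.$
So the terms of the sum are non-zero on pairwise disjoint sets, and the sum is uniformly small if $i_0$ is large.
In that case $\Psi$ is a local diffeomorphism which is the identity outside a small ball, hence a diffeomorphism preserving this ball.
It satisfies $\Psi(0)=0$ and $D\Psi(0)=e^{aB}.$ By the concavity of $\omega$,
\begin{equation}
\label{eq: modulus}
|c_iS_0(2^iz)-c_iS_0(2^iz')|\leq C\omega(2^{-i})\min\{1,2^i|z-z'|\}\leq C\omega(|z-z'|),
\end{equation}
where $C$ depends only on $\chi$ and $B.$

Next, we place such twists on the torus.
Put $a_k=1/k$ for even $k.$ For odd $k$, choose $a_k>0$ so that the matrices $e^{a_kB}$ stay away from $I$,
and are unbounded if this is possible.
Let $\tau_t$ be the translation by $te_1$, and consider the disjoint slabs
\[
\Sigma_k=\{x\in T^n\mid|x_2-2^{-k}|\leq2^{-k-2}\}\qquad(k\geq1).
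\]
We define integers $q_k$ and smooth diffeomorphisms $\Phi_k$ recursively, starting with $q_1=1.$
Given $q_k$, let $\Phi_k$ consist of $q_k$ identical twists with $a=a_k$, centred at the points $(l/q_k)e_1+2^{-k}e_2.$
We take their radius to be at most $\min\{2^{-k-3},1/(8q_k)\}$ and the sum in (\ref{eq: twist}) to be bounded by $1/(2k).$
Then $\Phi_k$ is supported in $\Sigma_k$ and commutes with $\tau_{1/q_k}.$
Let $q_{k+1}$ be a multiple of $8q_k$ which is so large that
\begin{equation}
\label{eq: tail}
|D(\Phi_k^{-1}\tau_s\Phi_k)-I|\leq1/k\qquad(0\leq s\leq1/q_{k+1}).
\end{equation}

Let $\Phi$ be the homeomorphism which equals $\Phi_k$ on $\Sigma_k$ and is the identity elsewhere.
It is a smooth diffeomorphism of the complement of $\Sigma=\{x_2=0\}.$
Let $S$ be the sum of the terms $c_iS_0(2^i\,\cdot)$ over all twists, translated to their centres.
At each point at most one term is non-zero, so $S$ is of class $C^{0,\omega}$ by (\ref{eq: modulus}). Moreover, $|S|\leq1/2.$
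We define
\[
\sigma=(I+S)^{-1}G\colon T^n\to GL(V)/G.
\]
By (\ref{eq: twist}), $\Phi$ is an isomorphism from $\sigma$ to the flat $G$-structure away from $\Sigma.$
Hence the homeomorphisms $f_t=\Phi^{-1}\tau_t\Phi$, $t\in\R/\Z$, are smooth and preserve $\sigma$ away from $\Sigma.$
Outside the slabs they agree with $\tau_t.$

For a set $J$ of positive integers, put $t(J)=\sum_{j\in J}1/(2q_j).$ These numbers are distinct in $\R/\Z.$
Let $\varepsilon_k$ be $1$ for $k\in J$ and $0$ otherwise. Then
\[
t(J)=t'+\frac{\varepsilon_k}{2q_k}+s,\qquad t'\in\frac1{q_k}\Z,\qquad0\leq s\leq\frac1{q_{k+1}},
\]
and on $\Sigma_k$ we have
\[
f_{t(J)}=\tau_{t'}\circ\big(\Phi_k^{-1}\tau_{\varepsilon_k/(2q_k)}\Phi_k\big)\circ\big(\Phi_k^{-1}\tau_s\Phi_k\big).
\]

Suppose that $J$ consists of even numbers.
Since $D\Phi_k\to I$ uniformly along the even $k$, this formula and (\ref{eq: tail}) show that
$Df_{t(J)}$ tends uniformly to $I$ as one approaches $\Sigma.$
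So $f_{t(J)}$ is a $C^1$ diffeomorphism, and it lies in $\Aut(\sigma)$ by continuity.

Suppose instead that $J$ is the set of all odd numbers.
For odd $k$, the translation $\tau_{t(J)}$ moves the centre $2^{-k}e_2$ out of the support of $\Phi_k.$
So $Df_{t(J)}(2^{-k}e_2)=e^{a_kB}$, whereas $Df_{t(J)}=I$ between the slabs.
Hence $f_{t(J)}$ is not of class $C^1$, and it is not Lipschitz if the $e^{a_kB}$ are unbounded.

Thus the group $H$ in question contains $f_t$ for uncountably many $t$, but not for all $t.$
Assume that $H$ were a Lie transformation group.
The circle $\{f_t\}$ is compact in the uniform topology, so $H\cap\{f_t\}$ would be a closed subgroup of $H.$
Being uncountable, it would have positive dimension.
Its continuous injection into the circle would then be onto, a contradiction.
\end{proof}

\begin{Rmk}
The second statement applies to metrics of every indefinite signature.
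The examples do not decide whether an automorphism of a merely continuous structure of finite type is determined by its germ.
We leave this question open.
\end{Rmk}

\subsection{The linear estimates}
\label{subsec: linear estimates}
For a function $F$ on a cube $Q$, we denote its mean by $F_Q$ and set
\[
\|F\|_{2,Q}^2=\frac1{|Q|}\int_Q|F|^2,\qquad
\mathcal E(F,Q)^2=\frac1{|Q|^2}\int_Q\int_Q|F(x)-F(y)|^2\,dx\,dy.
\]
Then $\|F-F_Q\|_{2,Q}\leq\mathcal E(F,Q)\leq2\|F\|_{2,Q}.$
If $u$ satisfies (\ref{eq: linear}) on a cube $Q$ of side $s$, integration gives
\begin{equation}
\label{eq: integrated}
\|\ell(Du-(Du)_Q)\|_{2,Q}\leq\epsilon\,\mathcal E(Du,Q)+\mu(s).
\end{equation}

The following Korn inequality is well known \cite{Necas, Smith}. We recall how it follows from finite type.

\begin{Lemma}
\label{lem: Korn}
Let $\g=\ker\ell$ be of finite type. There is a constant $K$ such that, for every cube $Q$ and every $u\in C^1(Q,V)$,
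some $p\in\p(\g)$ satisfies
\[
\|Du-Dp\|_{2,Q}\leq K\|\ell(Du)\|_{2,Q}.
\]
\end{Lemma}
\begin{proof}
As $\p(\g)$ is invariant under translations and dilations, we may fix $Q.$
Let $d$ be the order of $\g.$
The map $S^{d+1}V^*\otimes V\to S^dV^*\otimes E$ induced by $\ell$ has kernel $\g^{(d)}=0.$
So the derivatives of order $d+1$ of $u$, in the sense of distributions,
are linear combinations with constant coefficients of the derivatives of order $d$ of $\ell(Du).$
Ne\v cas' inequality \cite{Necas} states that on a bounded Lipschitz domain, for every integer $j$,
\[
\|w\|_{H^j}\leq C\big(\|w\|_{H^{j-1}}+\|Dw\|_{H^{j-1}}\big).
\]
Using it $d$ times, we obtain for $u\in H^1(Q,V)$
\[
\|Du\|_{L^2}\leq C\big(\|Du\|_{H^{-1}}+\|D^{d+1}u\|_{H^{-d}}\big)\leq C'\big(\|u\|_{L^2}+\|\ell(Du)\|_{L^2}\big).
\]
By Rellich's theorem, the operator $u\mapsto\ell(Du)$ from $H^1$ to $L^2$ is therefore bounded below
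on the orthogonal complement of its kernel.
The elements of the kernel satisfy $D^{d+1}u=0$, so the kernel is $\p(\g).$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: linear}]
All constants depend only on $\ell.$ Since $\p(\g)$ has finite dimension, its elements satisfy
\begin{equation}
\label{eq: Markov}
|Dp(x)-Dp(y)|\leq C_1\,\frac{|x-y|}{s'}\,\|Dp\|_{2,Q'}\qquad(x,y\in Q')
\end{equation}
on every cube $Q'$ of side $s'.$ Fix $\theta\in(0,1/2]$ with $C_1\theta\leq1/4.$

Let $Q''\subseteq Q'\subseteq Q$ be cubes of sides $\theta s'$ and $s'$, not necessarily concentric.
Put $A=(Du)_{Q'}$, $e=\mathcal E(Du,Q')$ and $\eta=K(\epsilon e+\mu(s')).$
By (\ref{eq: integrated}) and Lemma \ref{lem: Korn}, applied to $x\mapsto u(x)-Ax$, there is $p\in\p(\g)$ with
$\|Du-A-Dp\|_{2,Q'}\leq\eta.$ Then $\|Dp\|_{2,Q'}\leq e+\eta$, and so
\[
\mathcal E(Du,Q'')\leq C_1\theta(e+\eta)+2\theta^{-n/2}\eta\leq\tfrac12e+C_2\mu(s'),
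\]
provided that $\epsilon_0$ is small enough.
Let $e_j$ be the supremum of $\mathcal E(Du,Q')$ over the cubes $Q'\subseteq Q$ of side $\theta^js.$ We have shown that
\begin{equation}
\label{eq: decay}
e_{j+1}\leq\tfrac12e_j+C_2\mu(\theta^js).
\end{equation}
Summation gives $\sum_{i\geq j}e_i\leq2e_j+2C_2\mu^*(\theta^js).$

For $Q''\subseteq Q'$ as above, $|(Du)_{Q''}-(Du)_{Q'}|\leq\theta^{-n/2}\mathcal E(Du,Q').$
Two points $x,y\in Q$ with $|x-y|\leq\theta^js$ lie in a common subcube of side $\theta^js.$
Starting from it, we add up these differences along nested cubes shrinking to $x$ and to $y$, and find
\begin{equation}
\label{eq: oscillation}
|Du(x)-Du(y)|\leq2\theta^{-n/2}\sum_{i\geq j}e_i\leq C_3\big(e_j+\mu^*(\theta^js)\big).
\end{equation}
If $|Du|\leq1$, then $e_0\leq2$, and by (\ref{eq: decay}) the right-hand side tends to zero as $j\to\infty$, uniformly in $u.$
This proves (a).

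For (b), put $a=\sup_Q|Du|$ and $b=\sup_Q|\ell(Du)|.$
By Lemma \ref{lem: Korn}, there is $p\in\p(\g)$ such that $v=u-p$ satisfies $\|Dv\|_{2,Q}\leq Kb.$
Then $\|Dp\|_{2,Q}\leq a+Kb.$
Since $\ell(Dp)=0$, it follows from (\ref{eq: Markov}) that $v$ satisfies (\ref{eq: linear}) with the Dini modulus
\[
\nu(t)=\mu(t)+\epsilon C_1(a+Kb)\,t/s.
\]
Now (\ref{eq: oscillation}) for $v$, with $j=0$, gives
\[
\sup_Q|Dv|\leq Kb+C_3\big(2Kb+\mu^*(s)+2\epsilon C_1(a+Kb)\big),
\]
which is an estimate of the required form.
\end{proof}

Finally, we prove the interior estimate used for Theorem \ref{thm: elliptic}.

\begin{Prop}
\label{prop: interior}
Let $\ker\ell$ be elliptic. There is $\epsilon>0$ such that, for every cube $Q$ and every Dini modulus $\mu$,
the maps $u\in C^1(Q,V)$ which satisfy (\ref{eq: linear}) and $|Du|\leq1$ have equicontinuous derivatives on $\frac12Q.$
\end{Prop}
\begin{proof}
The $H^1$ solutions of $\ell(Dw)=0$ solve an elliptic system with constant coefficients.
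By interior regularity, there is $\theta\in(0,1/2)$ such that they all satisfy
$\mathcal E(Dw,\theta Q')\leq\frac18\|Dw\|_{2,Q'}$ on every cube $Q'.$
We claim that there is a constant $C$ such that, for all $v\in H^1(Q',V)$,
\begin{equation}
\label{eq: interior decay}
\mathcal E(Dv,\theta Q')\leq\tfrac14\|Dv\|_{2,Q'}+C\|\ell(Dv)\|_{2,Q'}.
\end{equation}
By scaling we may fix $Q'.$ If the claim fails, there are $v_k$ of mean zero with
$\|Dv_k\|_{2,Q'}=1$, $\ell(Dv_k)\to0$ in $L^2$ and $\mathcal E(Dv_k,\theta Q')>1/4.$
A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a solution $w.$
By ellipticity and Plancherel's theorem, $\|Dv\|_{L^2}\leq C\|\ell(Dv)\|_{L^2}$ for compactly supported $v.$
Applying this to $v_k-w$ multiplied by a cut-off function, we get $Dv_k\to Dw$ in $L^2(\theta Q').$
This contradicts the choice of $\theta.$

Now apply (\ref{eq: interior decay}) to $x\mapsto u(x)-(Du)_{Q'}x$ and use (\ref{eq: integrated}).
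For small $\epsilon$ and every cube $Q'\subseteq Q$ of side $s'$, this gives
\[
\mathcal E(Du,\theta Q')\leq\tfrac12\mathcal E(Du,Q')+C\mu(s').
\]
Let $r$ be the radius of $Q.$ Summing as in the preceding proof, we see that the mean of $Du$ over $Q(x,\theta^jr/2)$
converges to $Du(x)$ as $j\to\infty$, uniformly in $u$ and in $x\in\frac12Q.$
For fixed $j$ these means are uniformly Lipschitz in $x$, because $|Du|\leq1.$ The equicontinuity follows.
\end{proof}

\end{document}
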